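\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\ms}[1]{\langle #1\rangle}
\newcommand{\Drop}{\mathsf{Drop}}
\newcommand{\Convert}{\mathsf{Convert}}
\newcommand{\Restore}{\mathsf{Restore}}
\newcommand{\Fix}{\mathsf{Fix}}

\title{Sampling and counting $k$-SAT solutions up to the hardness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $k$-uniform CNF formulas in which every variable, or more generally every literal, occurs in at most $d\le(\e-o(1))2^{k/2}$ clauses. For each large fixed $k$, we draw an exactly uniform solution in expected linear time and approximate the number of solutions in quadratic time. The best previous algorithms for general formulas need $d=O(2^{k/2}/k)$. For even $k$, the constant $\e$ is optimal unless $\mathbf{NP}=\mathbf{RP}$.

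The sampler keeps its assignment uniform among the solutions of a formula in which some clauses have been shortened. It restores these clauses by following the dual solution of a local linear program. The main technical step shows that all feasible solutions of this program nearly agree.
\end{abstract}

\maketitle

\section{Introduction}

By the Lov\'asz local lemma, a $k$-uniform CNF formula is satisfiable if each variable occurs in at most $d\le 2^k/(\e k)$ clauses, and a solution can then be found efficiently \cite{EL75,MT10}. Sampling and counting solutions become hard much earlier. Bez\'akov\'a et al.\ \cite{BGGGS19} proved that approximate counting is $\mathbf{NP}$-hard for $d\ge5\cdot2^{k/2}$.

Moitra \cite{Moi19} gave the first algorithms for general formulas with $d$ exponential in $k$. Feng, Guo, Yin and Zhang \cite{FGYZ19} obtained almost linear-time sampling and almost quadratic-time counting for $k\ge20\log k+20\log d+60$. The coefficient of $\log d$ was then lowered to $13$, $5.741$, $5$ and $4.82$ \cite{FHY21,JPV21,HWY23,WY24}. Recently, Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26} reached the optimal coefficient $2$. Their condition is $4\e p(D+1)^2\le1$, where $p$ is the violation probability and $D$ is the dependency degree. Since $D$ can be nearly $kd$, this covers $d\le 2^{k/2}/(2\sqrt{\e}\,k)$.

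We remove the remaining factor of $k$ and, for even $k$, find the optimal constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $k_0$ such that the following holds for $k\ge k_0$ and $(\log k)^3/k\le\delta\le1/2$. Consider $k$-uniform CNF formulas on $n$ variables in which every literal occurs in at most
\[ d\le(1-\delta)\,\e\cdot2^{k/2} \]
clauses. Let $Z$ be the number of solutions and let $0<\eps<1$.
\begin{enumerate}
\item[(i)] An exactly uniform solution can be drawn in expected time $O_k(n)$.
\item[(ii)] An $\e^{\eps}$-approximation of $Z$ can be computed with probability at least $3/4$ in time $O_k(n^2/\eps^2)$, and deterministically in time $(n/\eps)^{O_k(1)}$.
\item[(iii)] Sampling within total variation distance $\eps$, and randomized $\e^\eps$-approximation of $Z$, are also possible in time $(nd/\eps)^{O(1/\delta)}$, where the implied constant is absolute.
\end{enumerate}
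\end{theorem}

The matching lower bound is the reduction of \cite{BGGGS19}, with its constant evaluated for large $k$.

\begin{proposition}\label{prop:hard}
Fix $\delta>0$ and let $k$ be sufficiently large. Unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS for the number of solutions of $k$-uniform CNF formulas in which every variable occurs in at most $\lceil(1+\delta)\,\e\cdot2^{\lceil k/2\rceil}\rceil$ clauses.
\end{proposition}

\begin{remark*}
For even $k$, the computational threshold is therefore $(\e+o(1))2^{k/2}$. For odd $k$, a factor of $\sqrt2$ remains between the two bounds. The constants hidden in (i) and (ii) are very large, and (iii) is the statement to use when $k$ grows with $n$. We do not obtain a single algorithm that is both linear in $n$ and polynomial in $d$, as \cite{LWYZZ26} does, up to logarithmic factors, in its smaller range.
\end{remark*}

\subsection{Algorithm overview}

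Suppose we look at one variable of a uniform solution and then replace it by a fresh random bit. The result is a uniform solution of another formula, in which the clauses satisfied by the old value are absent and the other clauses through the variable are shorter. We call such formulas \emph{states}. Our sampler always holds a uniform solution of a known state, and it stops when the state is the input formula.

Absent clauses can simply be checked. Regions crowded with short clauses can be thinned out by looking at more variables. A single potential function shows that both actions make progress. The difficult task is to restore a clause that has lost about half of its literals.

For this we use the linear relations between the solution counts of nearby states. Each relation can be realized by a randomized procedure. A linear programming certificate for a ratio of two counts can therefore be \emph{executed}: it turns a sample for one state into a sample for the other, with failure probability proportional to the error of the certificate. A program that allows $N$ modified clauses has error exponentially small in $N$, while a failure costs only $O_k(N)$ in potential. So a constant $N$ suffices.

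The constant $\e$ enters when we bound this error (Section~\ref{sec:contract}). Falsifying half of a clause shortens about $d$ other clauses. If their violation probabilities sum to $P$, then they transmit influence in proportion to $P$, but they also make the falsification less likely by a factor $\e^{-P}$. We then use $P\e^{-P}\le1/\e$. With both signs present, the shortened clauses may overlap or contradict each other, so this estimate cannot be iterated indefinitely. We iterate it $O(\delta^{-1}\log k)$ times under increasingly permissive sparsity thresholds, and the potential function controls everything else.

\subsection{Related work}

The closest result is \cite{LWYZZ26}, which gives exact sampling and both randomized and deterministic counting for general constraints. Samplers under conditions of the same form appear in \cite{Ach26,JMP26}. Degrees of order $2^{k/2}$, with smaller constants, were reached for monotone formulas by Hermon, Sly and Zhang \cite{HSZ19}, and for formulas with large clause intersections by Guo, Jerrum and Liu \cite{GJL19}.

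We use several known ideas. Keeping a sample exactly distributed given a changing state is the principle of the randomness recycler of Fill and Huber \cite{FH00}; see also \cite{FVY19}. Adding constraints one at a time follows \cite{WY24}, and identities between unnormalized measures are realized as sampling procedures in \cite{LWYZZ26}. Local linear programs entered this subject with \cite{Moi19}. Our telescoping argument is modelled on Weitz's recursion \cite{Wei06}, and the Cauchy--Schwarz step on its analyses in \cite{SSSY17,MP23}. For part (iii), we follow Jain, Mizgerd and Pham \cite{JMP26} in bounding the effect of one new constraint by a Dirichlet form.

\section{Preliminaries}

\subsection{Notation}

The logarithms $\log$ and $\ln$ have bases $2$ and $\e$. Numerical inequalities are asserted for $k\ge k_0$. The notation $O(\cdot)$ hides absolute constants, and $O_k(\cdot)$ hides constants depending only on $k$. Memory access and arithmetic have unit cost. For parts (i) and (ii) we fix $\delta=(\log k)^3/k$. Put
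\[ \lambda=2^{-k/2},\qquad h=\lambda/k^4,\qquad \alpha=\delta/10\in[1/k,1/20]. \]

A clause is a set $A$ of literals on distinct variables $\vbl(A)$. Its \emph{mass} is $m(A)=2^{-|A|}$. A \emph{base formula with parameter $\sigma$} is an indexed list $\Phi=(\Phi_b)$ of nonempty clauses of width at most $k$ such that every literal occurs in at most $d$ clauses, and the clauses containing any one variable have total mass at most $\sigma$. Each variable then lies in at most $6/\lambda$ clauses. We use only $\sigma=6\lambda$ and $\sigma=k^{11}\lambda$.

The input has $M\le 2dn$ clauses. Its first $i$ clauses form a base formula $\Phi^{(i)}$ with parameter $6\lambda$.

Two clauses of a base formula are adjacent if they share a variable. At most $(6\e k/\lambda)^{t-1}$ connected sets of $t$ clauses contain a given clause \cite{BCKL13}.

\subsection{States and splits}

A \emph{state} $\Psi$ of $\Phi$ has, for each index $b$, an entry $\Psi_b$ that is either a subset of $\Phi_b$ or the symbol $*$. We call $b$ \emph{intact} if $\Psi_b=\Phi_b$, \emph{cut} if $\Psi_b\subsetneq\Phi_b$, and \emph{open} if $\Psi_b=*$. The variables and mass of a clause in a state are those of its entry, and $m(*)=0$. Let $\Omega(\Psi)$ be the set of assignments of all $n$ variables that satisfy every entry other than $*$, and let $Z(\Psi)=|\Omega(\Psi)|$.

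A state is \emph{closed} if it has no open clause, and \emph{void} if some entry is empty. A non-void state is
\begin{itemize}
\item \emph{$\tau$-sparse} if the cut clauses containing any one variable have total mass at most $\tau$;
\item \emph{safe} if all clauses containing any one variable have total mass at most $\sqrt\lambda$.
\end{itemize}

Write $\Psi^{b\to A}$ for $\Psi$ with entry $b$ replaced by $A$. Write $\Psi|A$ for the state obtained by making all literals of $A$ false: an entry containing the negation of such a literal becomes $*$, and every other entry $\Psi_b\ne *$ becomes $\Psi_b\setminus A$. Exactly $m(A)Z(\Psi|A)$ members of $\Omega(\Psi)$ falsify $A$. This gives two kinds of identities:
\begin{align*}
\text{\emph{read} of a variable set $U$:}\qquad & Z(\Psi)=\sum_{A:\,\vbl(A)=U}m(A)\,Z(\Psi|A),\\
\text{\emph{test} of $A$ at $b$:}\qquad & Z(\Psi)=Z(\Psi^{b\to A})+m(A)\,Z(\Psi|A).
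\end{align*}
A test requires $A\subseteq\Psi_b$, or $A\subseteq\Phi_b$ if $b$ is open. Its first term is the \emph{successful} outcome. The test of $\Phi_b$ at an open $b$ is the \emph{check} of $b$. We call these identities \emph{splits} and write them as $Z(\Psi)=\sum_iw_iZ(\Theta_i)$, with children $\Theta_i$ and weights $w_i$.

Our procedures act on pairs $(\Psi,x)$ with $x\in\Omega(\Psi)$. Let $\ms\Psi$ be the measure giving weight $1$ to each such pair with state $\Psi$. To run a split \emph{forward}, find the child to which $x$ belongs and move there; if the child is $\Psi|A$, also resample $\vbl(A)$ uniformly. This sends $\ms\Psi$ to $\sum_iw_i\ms{\Theta_i}$. To run it \emph{backward} from a given child, move to $\Psi$; if the child is $\Psi|A$, also overwrite $\vbl(A)$ so that $A$ is falsified. This sends $\sum_iw_i\ms{\Theta_i}$ to $\ms\Psi$.

\subsection{The local lemma}

\begin{theorem}[\cite{EL75}, see also \cite{HSS11}]
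Consider finitely many bad events determined by independent variables, and write $E\sim E'$ if distinct events share a variable. Suppose that numbers $x_E\in(0,1)$ satisfy $\Pr[E]\le x_E\prod_{E'\sim E}(1-x_{E'})$. Then all bad events are avoided with positive probability. Conditioned on avoiding any set of the other bad events, $E$ has probability at most $x_E$.
\end{theorem}

Say that $\Theta$ \emph{loses} $b$ relative to $\Psi$ if $\Psi_b\neq*$ and either $\Theta_b=*$ or $\Theta_b\not\subseteq\Psi_b$. Define
\[ \kappa(\Psi,\Theta)=\prod_{b\text{ lost}}\bigl(1-2m(\Psi_b)\bigr). \]
For a safe state the local lemma applies with $x_b=2m(\Psi_b)$, because $2k\sqrt\lambda\le1/2$. Add the lost clauses one at a time to the other clauses of $\Psi$, all of which are implied by $\Theta$. We obtain
\begin{equation}\label{eq:lll}
Z(\Psi)>0\quad\text{and}\quad Z(\Psi)\ge\kappa(\Psi,\Theta)Z(\Theta)\qquad\text{for safe $\Psi$ and every $\Theta$.}
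\end{equation}

\section{The sampling algorithm}

\subsection{The potential}

Given a base formula, let $H(\Psi)=\sum_bH_b(\Psi)$, where
\[
H_b(\Psi)=\begin{cases}0&\text{if $b$ is intact},\\ 4m(\Phi_b)&\text{if $b$ is open},\\ k\,|\Psi_b|\min\{m(\Psi_b),h\}&\text{if $b$ is cut}.\end{cases}
\]
Note that $0\le H_b\le1$ and $\kappa(\Phi,\Psi)\ge\e^{-H(\Psi)}$.

\begin{lemma}\label{lem:pot}
Let $\Phi$ be a base formula with parameter $\sigma$.
\begin{enumerate}
\item[(a)] If two states differ only at indices $b$ for which $\Phi_b$ meets a fixed set of at most $k$ variables, their potentials differ by at most $7/k$.
\item[(b)] A read of one variable satisfies $\sum_iw_i\e^{H(\Theta_i)}\le\e^{3k^2\sigma}\e^{H(\Psi)}$.
\item[(c)] Every check satisfies
\begin{equation}\label{eq:descent}
\sum_{i:\,\Theta_i\text{ non-void}}w_i\e^{H(\Theta_i)}\le(1-\lambda^2)\e^{H(\Psi)}.
\end{equation}
If $\Psi$ is non-void and not $(k^{10}\sigma^2/\lambda)$-sparse, so does the following read. If some cut clause has mass above $k^4\sigma$, read all its variables. Otherwise, read one variable at which sparsity fails.
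\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the difference is at most $(6k/\lambda)k^2h+4k\sigma\le7/k$.

For (b), regard the value of the read variable $v$ as a fair bit. Newly open and newly cut clauses contribute at most $(4+2k^2)\sigma\le3k^2\sigma$. Put $\phi(j)=kj\min\{2^{-j},h\}$. Apart from any contribution it makes as an open clause, a cut clause of width $j$ containing $v$ changes its contribution from $\phi(j)$ to $\phi(j-1)$ or $0$. This change has mean at most $-k\min\{2^{-j},h\}$ and absolute value at most $\phi(j)$.

Let $s_v$ be the sum of $\min\{m(\Psi_b),h\}$ over these cut clauses, so $s_v\le6/k^4$. Their total change $X$ satisfies $\E X\le-ks_v$ and $|X|\le k^2s_v\le1$. Hence $\E\,\e^X\le1-ks_v+k^4s_v^2\le\e^{-ks_v/2}$, and
\begin{equation}\label{eq:read}
\sum_iw_i\e^{H(\Theta_i)-H(\Psi)}\le\exp(3k^2\sigma-ks_v/2).
\end{equation}

For (c), the check of a clause of mass $m\ge\lambda^2$ gives a factor at most $\e^{-4m}+m\e^{7/k}\le1-m$. When a whole clause of mass above $k^4\sigma$ is read, the child falsifying it is void. By (a) and (b), the factor is at most $\e^{3k^3\sigma}-k^4\sigma\e^{-7/k}\le1-\sigma$. In the last case, $s_v\ge(k^{10}\sigma^2/\lambda)\cdot h/(k^4\sigma)=k^2\sigma$, and we apply \eqref{eq:read}.
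\end{proof}

\subsection{The main algorithm}\label{sec:alg}

Start with a uniform assignment $x$. For $i=1,\dots,M$, take $\Phi^{(i)}$ as the base formula, with $\sigma=6\lambda$. Let $\Psi$ be the state in which clause $i$ is open and all others are intact. Until $\Psi=\Phi^{(i)}$, update $(\Psi,x)$ by the first applicable rule:
\begin{enumerate}
\item[(R1)] If some clause is open, run its check forward.
\item[(R2)] If $\Psi$ is not $36k^{10}\lambda$-sparse, run the read of Lemma~\ref{lem:pot}(c) forward.
\item[(R3)] If some cut clause $b$ has mass at most $h$, run $\Drop(b)$.
\item[(R4)] Run $\Restore(b)$ for a cut clause $b$.
\end{enumerate}
After stage $M$, output $x$. The choices left open by these rules are made using only the sequence of states seen between updates. A subroutine may \emph{fail}, and the algorithm then continues from the pair at which it failed.

A \emph{mixture} is a measure $\sum_\Theta c_\Theta\ms\Theta$, where $c_\Theta\ge0$ and $\Theta$ ranges over states with $Z(\Theta)>0$. Its \emph{cost} is $\sum_\Theta c_\Theta\e^{H(\Theta)}$, with $H$ taken for the base $\Phi^{(i)}$.

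\subsection{The $\Drop$ subroutine}

Two mutually recursive procedures start from a safe state $\Psi$. A failure at any depth ends all pending calls.

$\Convert(\Theta)$ first applies $\Drop$ to each clause that $\Theta$ loses relative to $\Psi$. Then, for each $b$ whose current entry differs from $\Theta_b$, it runs the test of $\Theta_b$ at $b$ forward. It fails as soon as a test is unsuccessful.

$\Drop(b)$ tries to reach $\Psi^-=\Psi^{b\to*}$. Let $A=\Psi_b$, $m=m(A)$ and $\kappa=\kappa(\Psi,\Psi^-|A)\ge1-2k\sqrt\lambda$.
\begin{itemize}
\item With probability $1-2m$, change the state to $\Psi^-$ and succeed.
\item With probability $m(1-2m)/\kappa$, which is at most $2m$, run $\Convert(\Psi^-|A)$. If it succeeds, overwrite $\vbl(A)$ to falsify $A$, change the state to $\Psi^-$ and succeed.
\item With the remaining probability, fail.
\end{itemize}

\begin{lemma}\label{lem:drop}
$\Drop(b)$ sends $\ms\Psi$ to $(1-2m)\ms{\Psi^-}$ on success, and to a mixture of cost at most $\lambda^{-2}m\,\e^{H(\Psi)}$ on failure. If $\Theta$ differs from $\Psi$ in $t$ entries, then $\Convert(\Theta)$ sends $\ms\Psi$ to $\kappa(\Psi,\Theta)\ms\Theta$ on success, and to a mixture of cost at most $t\lambda^{-2}\e^{H(\Psi)+t}$ on failure. From every starting assignment, the expected running times are $O_k(1)$ and $O_k(t+1)$.
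\end{lemma}

Lemma~\ref{lem:drop} is proved in Section~\ref{sec:sub}.

\subsection{The local linear program}

Call a base formula $\Phi$ \emph{admissible} if it has parameter $\sigma=k^{11}\lambda$ and each of its clauses has width $k$ or mass above $h$. Fix such a formula and a root clause. Let $\N_t$ be the set of states whose non-intact clauses all lie in some connected set of at most $t$ clauses containing the root. Let $\N_\infty$ be the set of all states.

The following splits of a non-void state are \emph{legal}. If the state is not closed, only the check of its first open clause is legal. If it is closed, all tests of nonempty clauses are legal, and so are all reads of nonempty subsets of some $\vbl(\Phi_b)$.

Introduce an unknown $u(\Theta)$ for each non-void $\Theta\in\N_N$, and set $u=0$ on void states. Consider these linear forms:
\begin{enumerate}
\item[(L1)] $\pm\bigl(u(\Psi)-\sum_iw_iu(\Theta_i)\bigr)$, for every legal split with all its states in $\N_N$;
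\item[(L2)] $u(\Psi)-\kappa(\Psi,\Theta)u(\Theta)$, for all $\Psi,\Theta\in\N_N$ with $\Psi$ safe.
\end{enumerate}
We call $u$ \emph{$\xi$-consistent} if $u\ge0$, $u(\Phi)=1$, and $\ell(u)\ge-\xi$ for each of these forms $\ell$. The true ratios $z^*(\Theta)=Z(\Theta)/Z(\Phi)$ are $0$-consistent. For finite $N$, the system can be written down in time $\e^{O_k(N)}$.

\begin{lemma}\label{lem:lp}
There is $K=K(k)$ such that every $2^{-N}$-consistent $u$ on $\N_N$ satisfies
\[ |u(\Psi)-z^*(\Psi)|\le\rho_N:=K\e^{-N/K}\qquad\text{for all }\Psi\in\N_1. \]
\end{lemma}

Lemma~\ref{lem:lp} is proved in Section~\ref{sec:contract}.

\subsection{The $\Restore$ subroutine}

When (R4) applies, let $\Phi'$ be $\Psi$ with $b$ made intact. Regard $\Phi'$ as a new base formula with root $b$. It is admissible, $\Psi$ belongs to its set $\N_1$, and all its states are states of $\Phi^{(i)}$.

Let $N=N(k)$ be a large constant, fixed in Section~\ref{sec:main}. Minimize $u(\Psi)$ over all $2^{-N}$-consistent $u$ for $\Phi'$, and call the optimum $\mathrm{OPT}$. Linear programming duality gives rational numbers $a_\ell,c_\Theta\ge0$ such that
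\begin{equation}\label{eq:dual}
u(\Psi)=\sum_\Theta c_\Theta u(\Theta)+\sum_\ell a_\ell\,\ell(u)\quad\text{identically in $u$},\qquad c_{\Phi'}-2^{-N}\sum_\ell a_\ell=\mathrm{OPT}.
\end{equation}
Here $c_{\Phi'}\ge0$ because $\mathrm{OPT}\ge0$.

Each form $\ell$ has positive terms $w\,u(\Theta)$ and negative terms $-w'u(\Theta')$, which we do not cancel against each other. It also has a procedure that sends $\sum w\ms\Theta$ to $\sum w'\ms{\Theta'}$ on success. For (L1) this is the split, run forward or backward; here we regard every outcome as a success. For (L2) it is $\Convert$.

$\Restore(b)$ is the following random walk, started at $(\Psi,x)$. At state $\Theta$, give weight $c_\Theta$ to stopping, and weight $a_\ell w$ to each positive term $w\,u(\Theta)$ of each form $\ell$. Choose an option with probability proportional to its weight. If a term is chosen, run the procedure of its form from that term. End the walk if the procedure fails, and continue otherwise.

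\begin{lemma}\label{lem:restore}
Suppose $\rho_N\le1$. Then $\Restore(b)$ sends $\ms\Psi$ to a mixture of cost at most $\e^{H(\Psi)+O_k(N)}$. If $x$ is uniform on $\Omega(\Psi)$, it ends in state $\Phi'$ with probability at least $1-2\rho_N$, and its expected running time is bounded in terms of $k$ and $N$.
\end{lemma}

Lemma~\ref{lem:restore} is proved in Section~\ref{sec:sub}.

\section{Accuracy of the linear program}\label{sec:contract}

In this section $\Phi$ is admissible, $\sigma=k^{11}\lambda$, and $H$ refers to $\Phi$. Put
\[ \eta=k^{-100},\qquad L=\lceil160\,\delta^{-1}\ln k\rceil,\qquad \tau_j=k^{32}\lambda\,\eta^{-5j}\quad(0\le j\le L). \]
Then $\tau_0=k^{10}\sigma^2/\lambda$. Also $\log(\tau_L/\lambda)=O(k/\log k)$, so $\tau_L\le\lambda^{0.9}$. In particular, $\tau_L$-sparse states are safe.

Fix $0<\xi\le1$ and $N\le\infty$. Let $z$ be $\xi$-consistent on $\N_N$, and let $y:\N_N\to\mathbb R$ satisfy
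\begin{equation}\label{eq:y}
|y|\le z,\qquad y(\Phi)=0,\qquad|\ell(y)|\le\xi\ \text{ for all forms $\ell$ of type (L1)}.
\end{equation}
We study bounds of the form
\begin{equation}\label{eq:star}
|y(\Psi)|\le C\,z(\Psi)^{1-\alpha}\e^{\alpha H(\Psi)}.
\end{equation}

\begin{proposition}\label{prop:contract}
Let $t\le N$ and $C\ge\lambda^{-5}\xi^\alpha$. If \eqref{eq:star} holds on $\N_t$, then it holds on $\N_{t-(L+1)2^k}$ with $(1-\lambda^3)C$ in place of $C$.
\end{proposition}

By (L2), $z(\Psi)\le2\e^{H(\Psi)}$, so \eqref{eq:star} holds on $\N_N$ with $C=2$. Iterating the proposition gives the following.

\begin{corollary}\label{cor:contract}
For finite $N$, \eqref{eq:star} holds on $\N_1$ with
\[ C=\max\bigl\{2(1-\lambda^3)^{\lfloor(N-1)/((L+1)2^k)\rfloor},\ \lambda^{-5}\xi^\alpha\bigr\}. \]
For $N=\infty$, it holds for all states with $C=\lambda^{-5}\xi^\alpha$.
\end{corollary}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
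Apply the corollary with $\xi=2^{-N}$, $z=(z^*+u)/2$ and $y=(z^*-u)/2$. On $\N_1$ we have $H\le7/k$, and hence $|u-z^*|=2|y|\le6C$.
\end{proof}

For the rest of the section, assume the hypotheses of Proposition~\ref{prop:contract}. Where $z>0$, put
\[ f=y/z,\qquad B=C(\e^H/z)^\alpha, \]
so that $|f|\le\min\{1,B\}$ on $\N_t$. Call a state \emph{reliable} if $z\ge\lambda^{-10}\xi$. Since $B\ge\lambda^{-5}(\xi/z)^\alpha$, we have
\begin{align}
\xi/z&\le\min\{\lambda^{10},\lambda^5B\}&&\text{at reliable states},\label{eq:rel}\\
B&\ge\lambda^{-4}&&\text{whenever }0<z<\lambda^{-20}\xi.\label{eq:tiny}
\end{align}

\subsection{Cutting one clause}

A \emph{step} is a pair $(\Psi,\Psi^+)$ in which $\Psi$ is closed, safe and reliable, and $\Psi^+=\Psi^{b\to A}\in\N_{t-2^k}$. We require that $b$ is intact in $\Psi$, that $A\subsetneq\Phi_b$, and that $m:=m(A)\le\sqrt\lambda$. For a step, define
\[
r(\Theta)=\frac{z(\Theta)}{z(\Psi)},\quad g(\Theta)=\frac{y(\Theta)-f(\Psi)z(\Theta)}{z(\Psi)},\quad p=m\,r(\Psi|A)+\lambda^2,\quad\Delta=|f(\Psi^+)-f(\Psi)|.
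\]
For the true weights, $p-\lambda^2$ is the probability that $A$ is falsified. If $\Theta\in\N_t$ and $r(\Theta)\le2$, then \eqref{eq:star} gives
\begin{equation}\label{eq:g}
|g(\Theta)|\le2B(\Psi)\sqrt{r(\Theta)}\,\bigl(1+\e^{\alpha(H(\Theta)-H(\Psi))}\bigr).
\end{equation}

\begin{lemma}\label{lem:crude}
Every step satisfies $p\le3m$, $|r(\Psi^+)-(1-p)|\le2\lambda^2$, and
\begin{equation}\label{eq:Delta}
\Delta\le(1+4\sqrt\lambda)\bigl(m|g(\Psi|A)|+2\lambda^5B(\Psi)\bigr).
\end{equation}
Consequently $\Delta=O(\sqrt{pm})B(\Psi)=O(m)B(\Psi)$.
\end{lemma}

\begin{proof}
We have $\Psi|A\in\N_t$ and $\kappa(\Psi,\Psi|A)\ge1-2k\sqrt\lambda$. Thus $r(\Psi|A)\le2$ by (L2), and $p\le3m$ since $m\ge\lambda^2$. The test of $A$ at $b$ is legal. With \eqref{eq:rel}, it gives the estimate for $r(\Psi^+)$ and also $|g(\Psi^+)+m\,g(\Psi|A)|\le2\lambda^5B(\Psi)$. Since $\Delta=|g(\Psi^+)|/r(\Psi^+)$, we get \eqref{eq:Delta}. The last claim follows from \eqref{eq:g}, Lemma~\ref{lem:pot}(a) and $pm\ge\lambda^4$.
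\end{proof}

\subsection{Clauses of about half the width}

A step has \emph{level} $j\in\{0,\dots,L\}$ if $\Psi^+$ is $\tau_j$-sparse, all cut clauses of $\Psi^+$ have mass above $\eta\lambda$, and $\Psi^+\in\N_{t-(L-j+1)2^k}$.

\begin{lemma}\label{lem:fine}
Every step of level $j$ satisfies $\Delta\le\gamma_jB(\Psi)\sqrt{p(m+\lambda)}$, where
\[ \gamma_L=O(1),\qquad\gamma_j=\e^{-\delta/4}\gamma_{j+1}+O(\eta^{2/5})\quad(j<L). \]
In particular, $\gamma_0=O(k^{-39})$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Lemma~\ref{lem:crude} covers $j=L$. Fix a step of level $j<L$.

\smallskip\noindent\textbf{A tree of splits.}
Let $R=\lfloor\eta^2/\tau_j\rfloor$. Grow a tree from $\Psi|A$, using the first applicable rule at each node.
\begin{itemize}
\item A void node is a leaf.
\item If there is an open clause, check the first one. The unsuccessful child is an \emph{interrupted} leaf.
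\item If the node is $\tau_{j+1}$-sparse, or its branch already contains $R$ reads, it is a leaf.
\item Otherwise, read one variable at which $\tau_{j+1}$-sparsity fails.
\end{itemize}
Let $w(\Theta)$ be the product of the weights on the branch to a leaf $\Theta$. The weights of the uninterrupted leaves form a probability distribution, in which reads return independent fair bits and checks succeed. We write $\E$ for expectation under this distribution.

A branch involves at most $2k+R$ variables: those of $A$, those read, and those of one unsuccessful check. At most $2^k$ base clauses contain them. Each of these variables belongs to the clause cut in $\Psi^+$, or to a clause that is non-intact when the variable is used. Hence all nodes lie in $\N_{t-(L-j)2^k}$. The clauses of $\Psi$ containing these variables have total mass at most $2\tau_j(2k+R)\le3\eta^2$, and the other clauses of $\Psi$ are unchanged. By (L2),
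\begin{equation}\label{eq:r}
r(\Theta)\le1+\eta\qquad\text{for every leaf }\Theta.
\end{equation}
The tree has depth at most $\lambda^{-2}$, and the internal nodes at each depth have total weight at most $1$. Summing (L1) over the tree and using \eqref{eq:rel}, we get
\begin{equation}\label{eq:tree}
m\sum_\Theta w(\Theta)r(\Theta)\le p,\qquad|g(\Psi|A)|\le\sum_\Theta w(\Theta)|g(\Theta)|+2\lambda^3B(\Psi).
\end{equation}
Here and below, the sums are over non-void leaves. Lemma~\ref{lem:pot} gives
\begin{equation}\label{eq:treeH}
\sum_\Theta w(\Theta)\e^{H(\Theta)-H(\Psi)}\le\exp(7/k+3k^2\sigma R)\le2.
\end{equation}

\smallskip\noindent\textbf{Masses along a random branch.}
Call a clause \emph{touched} once its entry has changed, including in the passage from $\Psi$ to $\Psi|A$. For an index $a$, let $q_a$ be its current mass if it is touched and cut, and let $q_a=0$ otherwise.

Successful checks do not change any $q_a$. In a read, a positive $q_a$ is unchanged if the clause avoids the variable, and otherwise is doubled or set to zero with equal probability. The remaining clauses through the variable are intact or untouched, so their expected increases sum to at most $\sigma+\tau_j\le2\tau_j$. Over the whole branch, the sum of $q_a$ over any fixed set therefore increases by at most $2\eta^2$ in expectation.

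Let $s=\log(\eta^3/\lambda)$, and define
\[
D_0=\{a:|\Psi_a|=k,\ |\Psi_a\cap A|\ge s\},\quad D_1=\{a:|\Psi_a|<k,\ \Psi_a\cap A\ne\varnothing\},\quad D=D_0\cup D_1.
\]
The clause $A$, and every clause of $\Psi$ of width less than $k$, has mass above $\eta\lambda$. Thus $|A|\le k/2+100\log k$ and
\begin{equation}\label{eq:D}
|D_0|\le\frac{d|A|}s\le d\Bigl(1+O\Bigl(\frac{\log k}k\Bigr)\Bigr),\qquad|D_1|\le\frac{2k\tau_j}{\eta\lambda}\le\lambda^{-1/5}.
\end{equation}
Since $2^i/i$ is nondecreasing on the positive integers, at the root we have
\begin{equation}\label{eq:init}
\sum_{a:\,|\Psi_a|=k}q_a\le\lambda^2\,\frac{2^{|A|}}{|A|}\sum_a|\Psi_a\cap A|\le\frac{\lambda^2d}m.
\end{equation}
Put $T=\sum_{a\in D_0}q_a$ and $Y=\sum_{a\notin D}q_a$. At the root, $Y\le kd\lambda^22^s\le\eta^2$. At the leaf, therefore,
\begin{equation}\label{eq:TY}
\E T\le\lambda^2d/m+2\eta^2,\qquad\E Y\le3\eta^2.
\end{equation}

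To bound the number of reads, let $G$ be the sum of $|\Theta_a|\min\{q_a,\tau_{j+1}\}$ over the cut clauses of the current node $\Theta$. By \eqref{eq:D} and \eqref{eq:init}, initially $G\le k(3/\eta+1)\le\eta^{-2}$. When $v$ is read, the touched cut clauses containing $v$ have total mass at least $\tau_{j+1}/2$. The term of each such clause decreases in expectation by at least $\min\{q_a,\tau_{j+1}\}$. The other terms increase in expectation by at most $2k\tau_j$ in total. So each read lowers $G$ by at least $\tau_{j+1}/4$ in expectation. As $G\ge0$, the probability of making $R$ reads is at most $4\eta^{-2}/(R\tau_{j+1})\le8\eta$.

\smallskip\noindent\textbf{Bad leaves.}
Call a non-void leaf \emph{good} if it is uninterrupted, $\tau_{j+1}$-sparse and has $Y\le\eta$. Call it \emph{bad} otherwise. The clauses checked on a branch have total mass at most $(k+R)\sigma\le2\eta^2$, which bounds the total weight of the interrupted leaves. With \eqref{eq:TY} and the bound on reads, the bad leaves have total weight $O(\eta)$. Apply \eqref{eq:g} and H\"older's inequality with reciprocal exponents $\frac12,\frac12-\alpha,\alpha$. By \eqref{eq:tree} and \eqref{eq:treeH},
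\begin{equation}\label{eq:bad}
m\sum_{\Theta\text{ bad}}w(\Theta)|g(\Theta)|=O(\eta^{2/5})B(\Psi)\sqrt{pm}.
\end{equation}

\smallskip\noindent\textbf{Good leaves.}
Leaves with $z=0$ contribute nothing, so fix a good leaf $\Theta$ with $z(\Theta)>0$. Call $a\in D$ \emph{main} if $q_a>\eta\lambda$, and put $S=\sum_{a\text{ main}}(q_a+\lambda)$. We claim that some $P\ge0$ satisfies
\begin{align}
|f(\Theta)-f(\Psi)|&\le(1+\lambda)\gamma_{j+1}B(\Theta)\sqrt{PS}+O(\eta)\bigl(B(\Psi)+B(\Theta)\bigr),\label{eq:leaf}\\
r(\Theta)&\le(1+O(\eta))\,\e^{-P}.\label{eq:P}
\end{align}
If $z(\Theta)<\lambda^{-20}\xi$, take $P=0$ and use $|f|\le1$, \eqref{eq:tiny} and \eqref{eq:r}.

Otherwise, let $\Theta^0$ be $\Psi$ with all touched clauses made intact. As in \eqref{eq:r}, $r(\Theta^0)\le1+\eta$. We form two chains from $\Theta^0$ by cutting one clause at a time. The first ends at $\Psi$, and its cuts have total mass at most $3\eta^2$. The second ends at $\Theta$ and cuts the main clauses first. Its other cuts have total mass at most $Y+\eta\lambda|D|=O(\eta)$.

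Let $\Theta'$ lie on a chain with endpoint $\Theta''$. It is closed and $\tau_{j+1}$-sparse, and it lies in $\N_{t-(L-j)2^k}$. Also $H(\Theta')\le H(\Theta'')$ and $\kappa(\Theta',\Theta'')=1$, so $z(\Theta')\ge z(\Theta'')-\xi$. Both endpoints have $z\ge\lambda^{-20}\xi/2$, by \eqref{eq:r}. Hence $\Theta'$ is reliable and $B(\Theta')\le(1+\lambda)B(\Theta'')$.

Thus every link of either chain is a step, and the links for main clauses have level $j+1$. Let $p_a$ be their parameters $p$, and put $P=\sum_{a\text{ main}}p_a$. Apply the induction hypothesis and Cauchy--Schwarz to these links, and Lemma~\ref{lem:crude} to all others. This proves \eqref{eq:leaf}. By Lemma~\ref{lem:crude}, the main links multiply $z$ by at most $\prod_a(1-p_a+2\lambda^2)\le\e^{-P+O(\lambda)}$. By (L2), the rest of the second chain adds at most $\xi\le\lambda^{20}z(\Theta)$. This proves \eqref{eq:P}.

\smallskip\noindent\textbf{Summing up.}
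At a good leaf, $H(\Theta)-H(\Psi)\le k^2(h|D|+Y)\le1$, so $B(\Theta)\le\e^\alpha r(\Theta)^{-\alpha}B(\Psi)$. Moreover, $|g(\Theta)|=r(\Theta)|f(\Theta)-f(\Psi)|$. Summing \eqref{eq:leaf} over the good leaves with $z>0$, and using \eqref{eq:tree} and Cauchy--Schwarz, gives
\begin{equation}\label{eq:good}
m\sum w|g|\le(1+\lambda)\e^\alpha\gamma_{j+1}B(\Psi)\sqrt p\,\Bigl(m\sum w\,r^{1-2\alpha}PS\Bigr)^{1/2}+O(\eta)B(\Psi)\sqrt{pm}.
\end{equation}
By \eqref{eq:P},
\[ r^{1-2\alpha}P\le(1+O(\eta))P\e^{-(1-2\alpha)P}\le\frac{1+O(\eta)}{\e(1-2\alpha)}. \]
By \eqref{eq:D}, $S\le T+\lambda|D_0|+\eta$. With \eqref{eq:TY} and $\lambda d\le(1-\delta)\e$, this yields
\[ m\sum wS\le\lambda^2d+m\lambda|D_0|+O(\eta)m\le(1-\delta)\,\e\,\Bigl(1+O\Bigl(\frac{\log k}k\Bigr)\Bigr)(m+\lambda). \]
Substitute \eqref{eq:bad} and \eqref{eq:good} into \eqref{eq:tree} and \eqref{eq:Delta}. The coefficient of $\gamma_{j+1}B(\Psi)\sqrt{p(m+\lambda)}$ has square at most
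\[ \frac{\e^{2\alpha}(1-\delta)}{1-2\alpha}\Bigl(1+O\Bigl(\frac{\log k}k\Bigr)\Bigr)\le\e^{-\delta/2}. \]
All other terms are $O(\eta^{2/5})B(\Psi)\sqrt{pm}$. This completes the induction. Finally, $\gamma_0=O(\e^{-\delta L/4}+\eta^{2/5}/\delta)=O(k^{-39})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contract}}

Let $\Psi\in\N_{t-(L+1)2^k}$. The claim is trivial if $\Psi=\Phi$ or $z(\Psi)=0$, and follows from \eqref{eq:tiny} if $0<z(\Psi)<\lambda^{-20}\xi$. Assume that none of these holds.

\smallskip\noindent\textbf{Case 1:} $\Psi$ is not closed or not $\tau_0$-sparse. Lemma~\ref{lem:pot}(c) gives a legal split satisfying \eqref{eq:descent}, and its children lie in $\N_t$. By (L1), \eqref{eq:star} and H\"older's inequality,
\[ |y(\Psi)|\le\xi+C(z(\Psi)+\xi)^{1-\alpha}(1-\lambda^2)^\alpha\e^{\alpha H(\Psi)}. \]
By \eqref{eq:rel}, it follows that $|f(\Psi)|/B(\Psi)\le\lambda^5+(1+\lambda^{10})(1-\alpha\lambda^2)\le1-\lambda^3$.

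\smallskip\noindent\textbf{Case 2:} $\Psi$ is closed and $\tau_0$-sparse. Choose a cut clause $b$ of least mass $m$, and let $\Psi^-$ be $\Psi$ with $b$ made intact. Put $\beta=\alpha H_b(\Psi)$. By (L2), $z(\Psi^-)\ge z(\Psi)-\xi$. Hence $(\Psi^-,\Psi)$ is a step and
\[ B(\Psi^-)\le(1+\lambda^{10})\e^{-\beta}B(\Psi). \]
If $m\le h$, then $\beta\ge km/2$, while $\Delta=O(m)B(\Psi^-)$ by Lemma~\ref{lem:crude}. If $m>h$, then $\beta\ge h$ and the step has level $0$, so Lemma~\ref{lem:fine} gives $\Delta\le3\gamma_0\tau_0B(\Psi^-)=O(h/k^3)B(\Psi^-)$. In both cases $\beta\ge\lambda^2$ and $\Delta\le\beta B(\Psi^-)/2$. Therefore
\[ |f(\Psi)|\le(1+\beta/2)B(\Psi^-)\le(1+\lambda^{10})\e^{-\beta/2}B(\Psi)\le(1-\lambda^3)B(\Psi). \]
This proves the proposition.\qed

\section{Analysis of the subroutines}\label{sec:sub}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
Dropping a clause preserves safety, so all recursive calls are defined. Call an invocation of $\Drop$ \emph{active} if it runs $\Convert$. An active invocation calls $\Drop$ on at most $6k/\lambda$ clauses, of total mass at most $k\sqrt\lambda$. It thus produces at most $2k\sqrt\lambda<1/2$ active invocations in expectation, whatever the assignment is. This gives the time bounds. It also shows that the probability of reaching recursion depth $j$ tends to zero.

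Suppose first that the calls to $\Drop$ made by a $\Convert$ behave as claimed. After each successful drop or test, the measure is then a multiple of $\ms{\Psi'}$ for the current state $\Psi'$, with coefficient at most $1$. The final coefficient is $\kappa(\Psi,\Theta)$. If $H^*$ bounds the potentials of these intermediate states, the failures form a mixture of cost at most
\begin{equation}\label{eq:convert}
\e^{H^*}\sum_{a:\,\Psi_a\ne\Theta_a}\bigl(\lambda^{-2}m(\Psi_a)+2\bigr).
\end{equation}
The term $2$ covers an unsuccessful test, by Lemma~\ref{lem:pot}(a). Taking $H^*=H(\Psi)+t$ proves the claim for $\Convert$.

Now consider a $\Drop$ whose recursive calls behave as claimed. Its first two branches produce $(1-2m)(\ms\Psi+m\ms{\Psi^-|A})$ and then run the test of $A$ at $b$ backward. The result is $(1-2m)\ms{\Psi^-}$. In \eqref{eq:convert} we may take $H^*=H(\Psi)+7/k$. So the failures have cost at most
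\[ 2m\,\e^{H(\Psi)}\Bigl(1+\e^{7/k}\bigl(k\lambda^{-3/2}+12k/\lambda\bigr)\Bigr)\le\lambda^{-2}m\,\e^{H(\Psi)}. \]

To remove the assumption on recursive calls, replace each $\Drop$ at depth $j$ by an ideal one. With probability $(1-2m)Z(\Psi^-)/Z(\Psi)$, it succeeds and returns an independent uniform member of $\Omega(\Psi^-)$. Otherwise it fails and leaves the pair unchanged. This probability lies in $[1-2m,1]$ by \eqref{eq:lll}, so the ideal procedure has the claimed output. By induction, so does the modified recursion. As $j\to\infty$, its output measures converge to those of the real procedure. There are finitely many states, so the claims pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:restore}]
Let $o(\Theta)$ be the total weight of the options at $\Theta$, and let $F=\sum_\Theta o(\Theta)\ms\Theta$. Let $\Pi$ be the substochastic matrix of one move of the walk on pairs, whose missing mass represents stopping or failing. Comparing coefficients of $u(\Theta)$ in \eqref{eq:dual} gives
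\[ F=\ms\Psi+F\Pi. \]
Hence the occupation measure $F'=\sum_{j\ge0}\ms\Psi\Pi^j$ is at most $F$. In particular, the walk visits only states with $o(\Theta)>0$ and ends almost surely.

The output measure of the walk is the measure that exits from $F'$ in one move. It is dominated by the measure that exits from $F$. Both have total mass $Z(\Psi)$, so they are equal. Thus the output is $\sum_\Theta c_\Theta\ms\Theta$, plus the failure mixture of each (L2) procedure multiplied by its $a_\ell$.

Evaluating \eqref{eq:dual} at $z^*$ gives $c_{\Phi'}\le z^*(\Psi)$, while $\mathrm{OPT}\ge z^*(\Psi)-\rho_N$ by Lemma~\ref{lem:lp}. Therefore
\[ c_{\Phi'}\ge z^*(\Psi)-\rho_N,\qquad\sum_\ell a_\ell\le2^N. \]
Since $z^*(\Psi)\ge1/2$ by \eqref{eq:lll}, the walk ends at $\Phi'$ with probability at least $c_{\Phi'}/z^*(\Psi)\ge1-2\rho_N$.

Setting all unknowns to $1$ in \eqref{eq:dual} gives $\sum_\Theta c_\Theta\le1+2^{N+1}$. Every state of $\N_N$ differs from $\Psi$ in at most $N$ entries, so the cost bound follows from Lemma~\ref{lem:drop}. These states also satisfy $Z(\Theta)\le2^NZ(\Psi)$, by \eqref{eq:lll}. The expected number of moves is therefore at most $2^N\sum_\Theta o(\Theta)=2^{O(N)}$. The size of the program and the expected time of one move are bounded in terms of $k$ and $N$.
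\end{proof}

\section{Analysis of the main sampling algorithm}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Every update sends $\ms\Psi$ to a mixture. By induction, conditioned on the sequence of states seen between updates, $x$ is uniform on $\Omega(\Psi)$. So the output is uniform, provided the algorithm terminates almost surely.

In stage $i$, put
\[ W(\Psi)=H(\Psi)+\ln\frac{Z(\Phi^{(i)})}{Z(\Psi)}. \]
By \eqref{eq:lll}, $W\ge0$. At the start of the stage, $W\le4\lambda^2$. We show that each update lowers $W$ by at least $\lambda^2$ in expectation.

A term $c_\Theta\ms\Theta$ of the output has probability $c_\Theta Z(\Theta)/Z(\Psi)$. Its contribution to the expectation of $\e^{W(\Theta)-W(\Psi)}$ is $c_\Theta\e^{H(\Theta)-H(\Psi)}$. By Jensen's inequality, a part of the output with probability $\pi$ and cost at most $J\e^{H(\Psi)}$ contributes at most
\begin{equation}\label{eq:jensen}
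\pi\ln(J/\pi)
\end{equation}
to the expected change of $W$. This expression is increasing in $\pi$ for $\pi\le J/\e$.

For (R1) and (R2), use \eqref{eq:jensen} with $\pi=1$ and $J=1-\lambda^2$.

For (R3), the clause has mass $m\le h$ and width at least $k/2$. Success has probability at least $1-2m$ and lowers $W$ by at least $k^2m/2-4\lambda^2$. By Lemma~\ref{lem:drop} and \eqref{eq:jensen}, failure contributes at most $2m\ln(\lambda^{-2})\le2km$. The expected change is at most $-m\le-\lambda^2$.

For (R4), ending at $\Phi'$ lowers $W$ by at least $kh$. By Lemma~\ref{lem:restore}, the other outcomes have probability at most $2\rho_N$ and contribute $O_k(N\rho_N)$. This tends to $0$ as $N\to\infty$, so we can fix $N=N(k)$ for which the expected change is at most $-\lambda^2$.

Each stage therefore makes at most $4$ updates in expectation. Maintain lists of the open clauses, of the cut clauses of each width, and of the variables violating sparsity. Each update then takes expected time $O_k(1)$, and there are $M=O_k(n)$ stages.
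\end{proof}

\section{Approximate counting}\label{sec:count}

\subsection{The counting algorithms}

Let $r_i=Z(\Phi^{(i)})/Z(\Phi^{(i-1)})$. Then $Z=2^n\prod_ir_i$, and $1/2\le r_i\le1$ by \eqref{eq:lll}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
In one run of the sampler, record for each $i$ whether the first check of stage $i$ succeeds. These indicators are determined by the sequence of states. Conditioned on the states of the earlier stages, the $i$-th indicator has mean $r_i$. Hence they are independent.

Average each indicator over $s=\lceil100M/\eps^2\rceil$ independent runs, and multiply the averages by each other and by $2^n$. The result has mean $Z$ and relative variance at most $(1+1/s)^M-1\le\eps^2/50$. By Chebyshev's inequality, it is within relative error $\eps/2$ with probability at least $0.92$. Aborting after ten times the bound on the expected running time loses probability at most $0.1$. The total time is $O_k(n^2/\eps^2)$.

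For the deterministic algorithm, take the base formula $\Phi^{(i)}$ with root $i$. The state in which only $i$ is open lies in $\N_1$ and has $z^*=1/r_i$. By Lemma~\ref{lem:lp}, any $2^{-N}$-consistent $u$ with a suitable $N=O_k(\log(n/\eps))$ gives this value within $\eps/(4M)$. Such a $u$ can be found by linear programming in time $\e^{O_k(N)}$.
\end{proof}

\subsection{The lower bound}

We use the following theorem of Sly and Sun \cite{SS14}. Let $d\ge3$, $a>0$ and $0\le\beta<1$. Suppose that the positive fixed point $r$ of
\[ F(r)=a\Bigl(\frac{1+\beta r}{1+r}\Bigr)^{d-1} \]
satisfies $|F'(r)|>1$. Then, unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS on $d$-regular graphs for $\sum_Ia^{|I|}\beta^{|E(I)|}$. The sum is over all vertex sets $I$, and $E(I)$ is the set of edges inside $I$.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $d=\lceil(1+\delta)\e\cdot2^{\lceil k/2\rceil}\rceil$. As in \cite{BGGGS19}, give each vertex of a $d$-regular graph $\lfloor k/2\rfloor$ variables. Give each edge the positive clause on the variables of its endpoints, with one further private variable if $k$ is odd.

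Group the solutions by the set $I$ of vertices whose variables are all false. Up to an explicit factor, their number is the sum above, with $a=1/(2^{\lfloor k/2\rfloor}-1)$, and with $\beta=0$ for even $k$ and $\beta=1/2$ for odd $k$. Since $r\le a$, the number $x=(d-1)(1-\beta)r$ stays bounded as $k\to\infty$. The fixed point equation gives $x\e^x\to(1+\delta)\e$. Thus $|F'(r)|=x/((1+r)(1+\beta r))>1$ for large $k$.
\end{proof}

\section{Formulas of unbounded width}

We now prove Theorem~\ref{thm:main}(iii). Fix $i$ and put $\Phi=\Phi^{(i-1)}$, which is admissible. Let $\mu$ be uniform on $\Omega(\Phi)$. Let $A$ be the $i$-th clause, and let $\chi$ be the indicator that $A$ is falsified.

Let $\Fix$ be the procedure that resamples the first violated clause of $\Phi$ until none remains. It terminates almost surely, since each resampling has positive probability of moving strictly closer to a fixed solution. Let $U$ range over the variable sets contained in a single clause of $\Phi^{(i)}$. For $x\sim\mu$, let $x^U$ be the result of resampling $U$ and then running $\Fix$.

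\begin{lemma}\label{lem:cov}
Let $f:\Omega(\Phi)\to[-1,1]$ have mean zero, and let $0<\xi\le1$. If $\E|f(x)-f(x^U)|\le\xi$ for every $U$, then $|\E_\mu[\chi f]|\le4\lambda^{-3}\xi^\alpha$.
\end{lemma}

\begin{proof}
Take $z=z^*$ and $y(\Psi)=Z(\Phi)^{-1}\sum_{x\in\Omega(\Psi)}\E f(\Fix(x))$. If $x\in\Omega(\Psi)$ violates the first open clause, then this is the clause that $\Fix$ resamples first. So $y$ satisfies the identity for every legal check exactly. For closed $\Psi$ we have $\Omega(\Psi)\subseteq\Omega(\Phi)$, so the identities for its legal splits hold within $\xi$ by assumption. This verifies \eqref{eq:y}.

Corollary~\ref{cor:contract} with $N=\infty$ gives $|y(\Phi|A)|\le3\lambda^{-5}\xi^\alpha$. The assumption for $U=\vbl(A)$ gives $|\E_\mu[\chi f]-\lambda^2y(\Phi|A)|\le\xi$.
\end{proof}

The next estimate is a form of Moser's counting argument \cite{Mos09}.

\begin{lemma}\label{lem:tail}
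In generating $x^U$, the probability that $\Fix$ makes at least $s\ge1$ resamplings is at most $\lambda^{s/2}$.
\end{lemma}

\begin{proof}
The process is the read of $U$ at $\Phi$, followed by checks of the first open clause, all run forward. Its resamplings are the unsuccessful checks. The read and each unsuccessful check open at most $6k/\lambda$ clauses. Hence the $s$-th unsuccessful check is among the first $7ks/\lambda$ checks, and at most $2^{|U|}(7\e k/\lambda)^s$ branches lead to it.

Such a branch ends in a state $\Theta$ with at most $12ks/\lambda$ open clauses, so $z^*(\Theta)\le2^s$ by \eqref{eq:lll}. Its probability is $2^{-|U|}\lambda^{2s}z^*(\Theta)$. The total is at most $(14\e k\lambda)^s\le\lambda^{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
If $k\ge20\log k+20\log(2d)+60$, the main theorem of \cite{FGYZ19} gives both algorithms in time $(nd/\eps)^{O(1)}$. So assume $2^k\le2^{80}(kd)^{20}$. Put $\zeta=\eps/(4M)$ and $\xi=(\lambda^3\zeta^2/4)^{1/\alpha}$. Let $s$ be the least integer with $\lambda^{s/2}\le\xi/4$, and let $t=\lceil4M4^{ks}/\xi^2\rceil$. Then $2^{ks}\le2^k(4/\xi)^4$ and $t=(nd/\eps)^{O(1/\delta)}$.

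Define a Markov chain $Q$ on $\Omega(\Phi)$. With probability $1/2$ it stays put. Otherwise, it picks a uniform connected set of at most $s$ clauses of $\Phi^{(i)}$, resamples their variables uniformly, and accepts the result if it satisfies $\Phi$. There are at most $M2^{ks}$ such sets, and we list them in advance. The matrix $Q$ is symmetric, with spectrum in $[0,1]$.

Let $\pi=\E_\mu\chi\le1/2$ and $f=Q^{2t}\chi-\pi$. The spectral decomposition gives
\[ \frac12\sum_{x,x'}\mu(x)Q(x,x')(f(x)-f(x'))^2\le\max_{0\le a\le1}a^{4t}(1-a)\le\frac1{4t}. \]
If $\Fix$ makes fewer than $s$ resamplings, then $x$ and $x^U$ differ only within one listed set, so $Q(x,x^U)\ge1/(2M4^{ks})$. By Lemma~\ref{lem:tail} and Cauchy--Schwarz,
\[ \E|f(x)-f(x^U)|\le2\lambda^{s/2}+2^{ks}\sqrt{M/t}\le\xi. \]
Lemma~\ref{lem:cov} now gives $\E_\mu(Q^t\chi-\pi)^2=\E_\mu[\chi f]\le\zeta^2$. So $t$ moves of $Q$ send the measure $\chi\mu$ to within $\ell^1$ distance $\zeta$ of $\pi\mu$.

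To add clause $i$, repeat the following round $\lceil\log(1/\zeta)\rceil$ times: if the current assignment falsifies $A$, make $t$ moves of $Q$. If $A$ is still falsified afterwards, halt with an arbitrary output. Starting from $\mu$, let $e_j$ be the $\ell^1$ distance after $j$ rounds from the uniform distribution on $\Omega(\Phi^{(i)})$. Splitting $\mu$ into $(1-\chi)\mu$ and $\chi\mu$ gives $e_j\le\zeta+\pi e_{j-1}$. Hence the final distance is at most $4\zeta$.

Adding all $M$ clauses gives total variation error at most $\eps$, in time $(nd/\eps)^{O(1/\delta)}$. For counting, use the product estimator of Section~\ref{sec:count} with $O(M/\eps^2)$ independent samples for each $\Phi^{(i-1)}$, chosen accurately enough that their total variation errors sum to at most $0.1$.
\end{proof}

\end{document}
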